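\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theostar}{Theorem}
\renewcommand{\thetheostar}{\Alph{theostar}}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Stab}{Stab}

\title{On diffuse subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that mapping class groups of orientable surfaces of finite type are virtually diffuse. In particular they virtually have unique products, and they virtually satisfy Kaplansky's unit conjecture over every integral domain. The proof rests on a convexity theorem: for every element $g$ of a suitable congruence subgroup and all simple closed curves $c,d$, the intersection number $i(g^kc,d)$ is a convex function of $k$.
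\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A point $a$ of a finite subset $A$ of a group $\Gamma$ is \emph{extremal} if there is no $g\neq1$ for which both $ga$ and $g^{-1}a$ lie in $A$. The group is \emph{diffuse}, a notion due to B.~Bowditch \cite{Bow}, when each of its non-empty finite subsets contains such a point. Diffuse groups have unique products \cite{Bow}. They therefore satisfy Kaplansky's unit conjecture \cite{Str}: over an integral domain $R$, all units of $R[\Gamma]$ have the form $\lambda g$ with $\lambda\in R^\times$ and $g\in\Gamma$. By G.~Gardam's counterexample \cite{Gar}, torsion-freeness alone does not give this conclusion.

S.~Kionke and J.~Raimbault \cite{KR} proposed to study the unit conjecture up to finite index, by geometric means. Building on the results of T.~Delzant \cite{Del} and Bowditch for residually finite hyperbolic groups, they proved that lattices in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$ and three-manifold groups are virtually diffuse. Residual finiteness is not enough for this. A.~Ng \cite{Ng} found finitely generated, torsion-free, residually finite groups which are not virtually diffuse. N.~Bengi and D.~Wise \cite{BW} found some in which every subgroup of finite index contains the group used by Gardam.

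The results for hyperbolic groups and lattices come from an action on a hyperbolic space in which, after passing to finite index, each non-trivial element is unipotent or has large translation length. Mapping class groups lie outside the scope of this argument. Every subgroup of finite index contains products of free groups, and its action on the curve graph has many elliptic elements as well as pseudo-Anosov elements of uniformly bounded translation length. In this paper we settle their case by a different method.

\subsection{Results}

\subsubsection{Mapping class groups}
Let $S$ be a closed oriented surface of genus at least two and let $\pi=\pi_1(S)$. For a characteristic subgroup $\Pi\le\pi$ of finite index, the \emph{congruence subgroup} $\Gamma(\Pi)$ is the kernel of $\Mod(S)\to\Out(\pi/\Pi)$.

\begin{theostar}\label{thm:A}
The mapping class group of any orientable surface of finite type has a diffuse subgroup of finite index. For a closed surface of genus at least two, all sufficiently deep congruence subgroups are diffuse.
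\end{theostar}

\begin{corollary*}
Every such mapping class group has a subgroup $\Gamma$ of finite index such that, for every integral domain $R$, the ring $R[\Gamma]$ has no zero divisors and only trivial units.
\end{corollary*}

Theorem \ref{thm:A} was known for surfaces with boundary, whose mapping class groups are left-orderable \cite{RW}. It was also known in genus at most two, where the groups are virtually iterated extensions of free groups. For closed or punctured surfaces of higher genus we know of no earlier result on unique products or on units in finite index. The zero divisor and Atiyah conjectures for these groups are studied by S.~Fisher and A.~Ng in \cite{FN}.

\subsubsection{Convexity of intersection numbers}
Write $i(\cdot,\cdot)$ for the geometric intersection number. Theorem \ref{thm:A} is a consequence of the following inequality.

\begin{theostar}\label{thm:B}
Let $S$ be closed of genus at least two. There is a congruence subgroup $\Gamma\le\Mod(S)$ such that
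\begin{equation}\label{eq:convex}\tag{$\ast$}
 i(gc,d)+i(g^{-1}c,d)\ \ge\ 2\,i(c,d)
\end{equation}
for all $g\in\Gamma$ and all simple closed curves $c,d$. Moreover, for every hyperbolic metric on $S$ the length of $g^kc$ is a convex function of $k\in\ZZ$.
\end{theostar}

For Dehn twists, convexity of lengths is due to S.~Kerckhoff \cite{Ker}; for convexity of intersection numbers see F.~Luo \cite{Luo}. On the torus, \eqref{eq:convex} holds as soon as $|\operatorname{tr}g|\ge2$, by the identity $g+g^{-1}=\operatorname{tr}g$. Theorem \ref{thm:B} says that in higher genus, too, finitely many congruence conditions remove every obstruction.

The proof does not use the Nielsen--Thurston classification. Suppose that \eqref{eq:convex} fails, and take $i(c,d)$ minimal. A surgery argument shows that $g^{\pm1}d$ runs between the parallel strands of $c$, and $g^{\pm1}c$ between those of $d$. If $i(c,d)$ is large and $g$ does not twist much around the curves it fixes, this produces a curve which $g$ moves by a non-zero but bounded amount (Section \ref{sec:minimal}). Deep congruence subgroups do not allow this (Section \ref{sec:congruence}). Large twisting is removed beforehand, in Section \ref{sec:curves}.

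\section{Diffuse groups and convex mapping classes}

\subsection{Conventions}
We fix a hyperbolic metric on $S$, so that $\pi$ acts on $\HH^2$. A \emph{curve} is a non-trivial conjugacy class in $\pi$, identified with its oriented closed geodesic. Thus ``$g$ fixes $x$'' includes the orientation. A curve is \emph{simple} if it is primitive and has no self-crossing. Its \emph{lifts} are the lines above it in $\HH^2$.

The number $i(x,y)$ is the least number of crossings between transverse representatives of $x$ and $y$. In particular $i(x,x)$ counts each self-crossing twice. If $\gamma\in\pi$ represents $x$ and $y$ is primitive, then $i(x,y)$ is the number of $\langle\gamma\rangle$-orbits of lifts of $y$ crossing the axis of $\gamma$. We refer to \cite{FM} for the basic facts on curves and mapping classes.

\begin{definition}
A pair $(c,d)$ of simple curves is \emph{bad} for $g\in\Mod(S)$ if \eqref{eq:convex} fails for it. We call $g$ \emph{convex} if it has no bad pair.
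\end{definition}

Since $i(gc,d)=i(c,g^{-1}d)$, the condition is symmetric in $c$ and $d$. Convexity is invariant under inversion and conjugation.

\subsection{From convexity to diffuseness}
The next lemma replaces the metric criterion of \cite[Lemma 5.1]{Bow}.

\begin{lemma}\label{lem:diffuse}
A torsion-free subgroup $\Gamma\le\Mod(S)$ consisting of convex elements is diffuse.
\end{lemma}

\begin{proof}
Enumerate the pairs $(c_j,d_j)$, $j\ge1$, of simple curves and put $F_j(a)=i(ac_j,d_j)$. Let $A=A_0\subset\Gamma$ be finite and non-empty, and let $A_j$ be the set where $F_j$ attains its maximum on $A_{j-1}$. The intersection $A_\infty$ of these sets is non-empty. Its elements act in the same way on unoriented simple curves, so any two differ by an element of finite order. Hence $A_\infty$ is a single point $a$.

Suppose that $g^{\pm1}a\in A$. We have $F_j(ga)+F_j(g^{-1}a)\ge2F_j(a)$, so by induction $g^{\pm1}a\in A_j$ for all $j$. Thus $ga=a$, and $a$ is extremal.
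\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, assuming Theorem \ref{thm:B}]
The kernel of the action on $H_1(S;\ZZ/3)$ is a torsion-free congruence subgroup. So Lemma \ref{lem:diffuse} gives the result for closed surfaces of genus at least two.

Free groups and surface groups are diffuse, and an extension of diffuse groups is diffuse \cite{Bow}. Virtual diffuseness therefore passes from the quotient to the total group in the Birman exact sequence and in the central extension obtained by capping a boundary component. Apart from a few surfaces with virtually free mapping class group, every other case is reached in this way, up to finite index, from a closed surface of genus at least two, the once-punctured torus or the thrice-punctured sphere. The groups of the last two surfaces are virtually free.
\end{proof}

\subsection{Related questions}
The group in Theorem \ref{thm:A} maps onto a subgroup of finite index in the integral symplectic group. Diffuseness does not pass to quotients, so we obtain nothing about that lattice. Also, our proof uses compactness and gives no explicit subgroup.

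\begin{question}
Is the kernel of the action on $H_1(S;\ZZ/m)$ diffuse for large $m$?
\end{question}

\begin{question}
Is $\Out(F_n)$ virtually diffuse?
\end{question}

\section{Curves on surfaces}\label{sec:curves}

This section collects the elementary tools. Smoothing of crossings \cite{Thu}, loops made of an arc from each of two curves \cite{PS}, relative twisting \cite{MM} and fractional twist coefficients \cite{HKM} are all familiar. We give proofs of the precise forms that we need.

\subsection{Surgery}

\begin{lemma}\label{lem:smooth}
Let $d$ be simple and let $y$ be any curve. If \eqref{eq:convex} holds for all pairs $(c,d)$ with $c$ simple and $i(c,d)\le i(y,d)$, then it holds for $(y,d)$.
\end{lemma}

\begin{proof}
It suffices to find a simple multicurve $y^*$ with $i(y^*,d)=i(y,d)$ and $i(y^*,g^{\pm1}d)\le i(y,g^{\pm1}d)$. We may assume $i(y,d)>0$. Perturb the geodesic $y$ to a generic immersion meeting $d$ and $g^{\pm1}d$ minimally, and cut $S$ along $d$. Then $y$ falls into essential arcs: in the universal cover of the cut surface, each joins two distinct boundary lines. We resolve the double points one at a time, keeping the arcs essential and discarding closed components.

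If two different arcs cross, lift them to crossing arcs from $B_1$ to $B_2\ne B_1$ and from $B_3$ to $B_4\neq B_3$. One of the two other ways of pairing these four lines has no equal pair, and we use that resolution.

If an arc crosses itself, write it as $pwq$ with $w$ a loop. Replace it by $pq$ if this is essential. Otherwise $pwp^{-1}$ moves the boundary line on which the lift of $p$ starts, so $pw^{-1}q$ is essential, and we use that instead.

The final multicurve has no bigon with $d$. No crossing with $g^{\pm1}d$ has been created.
\end{proof}

\begin{lemma}\label{lem:bicorn}
Let $m$ be a lift of a simple curve $e$, and let $\gamma\in\pi$. Suppose that a line $l$ crosses $m$ and $\gamma m\neq m$ with the same sign. Then the axis of $\gamma$ crosses $m$. Between $m$ and $\gamma m$ it crosses the same lifts of $e$ as $l$ does, so $i(\gamma,e)$ is one more than their number.
\end{lemma}

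\begin{proof}
The half-plane bounded by $m$ and containing $\gamma m$ is mapped properly into itself by $\gamma$. So the axis crosses $m$. For both lines, the lifts crossed in between are those which separate $m$ from $\gamma m$.
\end{proof}

\subsection{Grids}
Let $c,d$ be simple curves which cross. The graph $c\cup d$ has $i(c,d)$ vertices. A face which is a disc with four sides is a \emph{square}, and we identify it with the Euclidean unit square.

A \emph{grid} is a compact quadrilateral in $\HH^2$ with two opposite sides on lifts of $c$ and the other two on lifts of $d$. The lifts of a simple curve are disjoint, so any lift meeting a grid traverses it. A grid is therefore tiled by squares and has Euclidean coordinates. The lifts of $c$ in it are its \emph{rows} and the lifts of $d$ are its \emph{columns}.

\begin{lemma}\label{lem:overlap}
Let $G$ be a grid. If $\delta\in\pi$ takes an interior point $p$ of $G$ to an interior point $p+v$, then $\delta$ acts on all of $G\cap(G-v)$ as the translation by $v$.
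\end{lemma}

\begin{proof}
Near $p$ the map $\delta$ is an isometry preserving the orientation and the rows, so it is a translation or a half-turn. This formula propagates from square to square over the whole overlap. A half-turn would fix the point $p+v/2$, which is impossible.
\end{proof}

\subsection{Twisting}\label{sec:twisting}
Let $x$ be a primitive curve, represented by $\gamma$. Identify each of the two open arcs of $\partial\HH^2$ between the fixed points of $\gamma$ with $\RR$, in such a way that $\gamma$ acts by $+1$. For a line $l$ crossing the axis, let $\tw(l)$ be the coordinate of its right endpoint minus that of its left endpoint. For two such lines,
\begin{equation}\label{eq:count}
 \Bigl|\,\#\{k:\gamma^km\text{ crosses }l\}-|\tw(l)-\tw(m)|\,\Bigr|\le1 .
\end{equation}
If a simple curve $c$ crosses $x$, the values of $\tw$ on its lifts therefore differ by at most $1$. We let $\tw_x(c)$ be one of them.

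A mapping class $g$ fixing $x$ has a lift $\tilde g$ which commutes with $\gamma$. Let $\rho_x(g)$ be the translation number of $\tilde g$ on the right arc minus that on the left arc. Then
\begin{equation}\label{eq:rho}
 |\tw(\tilde gl)-\tw(l)-\rho_x(g)|\le2,\qquad |\tw_x(gc)-\tw_x(c)-\rho_x(g)|\le3 .
\end{equation}
The function $\rho_x$ is additive on commuting elements. For $x$ simple, let $T_x$ be the Dehn twist with $\rho_x(T_x)=1$. If $z$ is a simple curve whose geodesic is disjoint from $x$, then $\rho_x(T_z)=0$.

If $g$ also preserves a closed geodesic crossing $x$, then $\rho_x(g)=0$. Indeed $\tw$ is bounded on the lifts of that geodesic, and \eqref{eq:rho} applies to all powers of $g$. Hence the primitive curves $x$ fixed by $g$ with $\rho_x(g)\ne0$ form, up to orientation, a simple multicurve $Z(g)$.

We shall also use the obvious bound, valid for arbitrary curves $c,e$,
\begin{equation}\label{eq:lip}
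 |i(T_xc,e)-i(c,e)|\le i(c,x)\,i(e,x).
\end{equation}

\begin{lemma}\label{lem:spiral}
There is an absolute constant $C$ with the following properties. Let $c,e$ be simple curves crossing a primitive curve $x$. If $\pm(\tw_x(c)-\tw_x(e))\ge C$, then $x$ is simple and
\[
 i(c,e)=i(T_x^{\mp1}c,e)+i(c,x)\,i(e,x).
\]
Moreover, in all cases $i(c,e)\ge\bigl(|\tw_x(c)-\tw_x(e)|-C\bigr)\,i(c,x)\,i(e,x)$.
\end{lemma}

\begin{proof}
Suppose that $\tw_x(c)-\tw_x(e)$ is large and positive; the other sign is symmetric. By \eqref{eq:count} there are lifts $l,m$ of $c,e$ such that $\gamma^jl$ crosses $\gamma^km$ whenever $|j-k|\le20$. The grids bounded by these lines form a flat strip with $i(c,x)$ rows and $i(e,x)$ columns per period. Rescale its coordinates $(\xi,\zeta)$ so that $\gamma$ is the translation by $(1,1)$.

Suppose that $\delta\in\pi$ identifies two points with $|\xi-\zeta|\le1$. After multiplying by powers of $\gamma$ we may assume that both lie in $[-1,2]^2$. Lemma \ref{lem:overlap}, applied to the grid $[-10,10]^2$, shows that $\delta\gamma$ and $\gamma\delta$ agree at a point. So $\delta$ commutes with $\gamma$ and is a power of it. Thus this substrip projects to an embedded annulus, and $x$ is simple.

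In a subannulus of horizontal width one, replace each horizontal arc of $c$ by the vertical arc with the same endpoints in $S$. This yields $T_xc$ or $T_x^{-1}c$, and it removes $n=i(c,x)i(e,x)$ crossings with $e$.

Put $F(j)=i(T_x^jc,e)$. By \eqref{eq:rho} the argument applies to $T_x^jc$ for every $j\ge0$. With \eqref{eq:lip} it shows that one of $F(j\pm1)$ equals $F(j)-n$. If it were $F(j+1)$, then $F$ would decrease for ever. Hence $F(-1)=F(0)-n$. The last assertion follows by iteration, after enlarging $C$.
\end{proof}

\begin{lemma}\label{lem:untwist}
There is an absolute constant $M_0>0$ such that the following holds. If $g$ is not convex and fixes a simple curve $x$ with $|\rho_x(g)|\ge M_0$, then $gT_x^m$ is not convex for any $m\in\ZZ$.
\end{lemma}

\begin{proof}
Let $(c,d)$ be bad for $g$. Put $T=T_x$ and $n=i(c,x)i(d,x)$, and note that $T$ commutes with $g$. If $n=0$ the same pair is bad for $gT^m$. So let $n>0$. Replacing $g$ by $g^{-1}$ if necessary, assume $\rho=\rho_x(g)>0$.

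For $k\in\{-1,0,1\}$ put $F_k(j)=i(g^kT^jc,d)$. These functions are $n$-Lipschitz. By Lemma \ref{lem:spiral} and \eqref{eq:rho} there are an integer $j_0$ and an absolute integer $C_1$ such that $F_k$ has slope $n$ for $j\ge j_0-k\rho+C_1$ and slope $-n$ for $j\le j_0-k\rho-C_1$. Take $M_0=4C_1$.

The function $\Phi=F_1+F_{-1}-2F_0$ has constant values $\Phi_\pm$ near $\pm\infty$. For $j\ge j_0+C_1$ it is non-increasing, so $\Phi(j)\ge\Phi_+$. Likewise $\Phi(j)\ge\Phi_-$ for $j\le j_0-C_1$. On $[j_0-C_1,j_0+3C_1]$ the sum $F_1+F_{-1}$ is constant. For $|j-j_0|\le C_1$ we have $F_0(j)\le F_0(j_0+C_1)+2C_1n=F_0(j_0+3C_1)$, and hence $\Phi(j)\ge\Phi(j_0+3C_1)\ge\Phi_+$.

Since $\Phi(0)<0$, one of $\Phi_\pm$ is negative. For $j$ far out on that side,
\[
 F_1(j+m)+F_{-1}(j-m)-2F_0(j)=\Phi_\pm<0 .
\]
This says that $(T^jc,d)$ is bad for $gT^m$.
\end{proof}

\section{Minimal failures of convexity}\label{sec:minimal}

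The geometric part of the proof is the following statement. It involves no congruence condition.

\begin{prop}\label{prop:witness}
For every $M$ there is $N=N(M,S)$ with the following property. Suppose that $g$ is not convex and that $|\rho_x(g)|\le M$ for all primitive curves $x$ fixed by $g$. Then one of the following holds:
\begin{enumerate}[(i)]
\item $g$ has a bad pair $(c,d)$ with $i(c,d)\le N$;
\item there is a primitive curve $x$ with $gx\neq x$, $i(x,x)\le N$ and $i(gx,x)\le N$.
\end{enumerate}
\end{prop}

Throughout this section $g$ is as in the proposition and $(c,d)$ is a bad pair with $a=i(c,d)$ minimal. We write $c_k=g^kc$ and $d_k=g^kd$. Then
\begin{equation}\label{eq:known}
 i(c_k,d_l)\le2a\qquad\text{for }|k-l|\le1 .
\end{equation}
We assume that $a$ is large in terms of $M$ and $S$, and we prove (ii). Implied constants depend only on $M$ and $S$.

\subsection{Interlacing}

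\begin{lemma}\label{lem:gap}
Let $Q$ be a grid. Suppose that its top and bottom sides project to disjoint embedded arcs of $c$ and are oriented in the same direction. Then some lift of $d_1$ or $d_{-1}$ meets both lateral sides of $Q$. The same holds with the roles of $c$ and $d$ exchanged.
\end{lemma}

\begin{proof}
Let $\eta$ be an arc in $Q$ from top to bottom. Its endpoints cut $c$ into two arcs. Closing these up with $\eta$ gives two loops $c',c''$. Their free homotopy classes do not depend on $\eta$, because the two endpoints range over disjoint arcs of $c$. Taking $\eta$ to be a lateral side, Lemma \ref{lem:bicorn} shows that $i(c',d)$ and $i(c'',d)$ are positive and have sum $a$. By minimality and Lemma \ref{lem:smooth}, both $(c',d)$ and $(c'',d)$ satisfy \eqref{eq:convex}.

Suppose that the conclusion fails, and let $\sigma=\pm1$. The lifts of $d_\sigma$ cut $Q$ along disjoint chords, none of which separates the top from the bottom. So $\eta$ can be chosen to miss all of them. It follows that $i(c',d_\sigma)+i(c'',d_\sigma)\le i(c,d_\sigma)$. Adding these two inequalities gives \eqref{eq:convex} for $(c,d)$, a contradiction.
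\end{proof}

\subsection{A short loop in the flat part}\label{sec:loop}
We look for a short loop far from the faces which are not squares. The counting argument resembles those used to find wide cylinders on flat surfaces, as in \cite{Vor}.

There are no bigons, and the sum over all faces $F$ of $\frac14\#\{\text{sides of }F\}-\chi(F)$ equals $|\chi(S)|$. Hence the faces which are not squares have at most $E=12|\chi(S)|$ sides in total. Put $\eps=10^{-4}/E$, choose $\Lambda\ge1$ with $\eps\Lambda^2\ge2(M+5)$, and set
\[
 L=\lceil10\Lambda\sqrt a\,\rceil,\qquad R=\lceil\sqrt a/\Lambda\rceil,\qquad X=\lfloor\eps L\rfloor,\qquad Y=\lfloor\eps R\rfloor .
\]
All four numbers have order $\sqrt a$, and $10a\le LR\le11a$.

Call a vertex \emph{good} if a lift of it is the centre of two grids
\[
 H=[-10L,10L]\times[-10Y,10Y],\qquad V=[-10X,10X]\times[-10R,10R].
\]
To construct $H$ one starts with a segment of $20L$ edges of $c$ and adds layers of squares above and below. If this fails, the vertex is reached from one of the at most $E$ exceptional sides by one of $20L$ horizontal moves followed by one of $10Y$ vertical moves. The same applies to $V$. So at most $200E(LY+RX)<a/2$ vertices are not good.

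Cut $c$ into $\lceil a/L\rceil$ blocks of at most $L$ consecutive vertices, and cut $d$ into $\lceil a/R\rceil$ blocks of at most $R$ consecutive vertices. There are fewer than $a/4$ pairs of blocks. Hence two good vertices $p\ne q$ have the same sign and lie in the same block of $c$ and the same block of $d$. We use the grids $H,V$ centred at a lift of $p$. We write $l_j$ for their rows and $m_i$ for their columns.

Put $\|(s,t)\|=\max(|s|/L,|t|/R)$. A \emph{period} is a non-zero integer vector $(s,t)$ of norm at most $2$ for which some $\gamma\in\pi$ takes the vertex $(0,-t)$ to $(s,0)$ and preserves both coordinate directions. Such a $\gamma$ acts as the translation by $(s,t)$ on $[-10X,10X]\times[-t-10Y,-t+10Y]$. Since $2L<a$, neither $s$ nor $t$ is zero. By Lemma \ref{lem:bicorn} the axis of $\gamma$ crosses $l_0$ and $m_0$, and
\[
 i(\gamma,d)=|s|,\qquad i(\gamma,c)=|t| .
\]
By Lemma \ref{lem:overlap}, if two distinct interior vertices of $H$ have the same image in $S$ and their difference has norm at most $2$, $|s|\le 2L$ being its first coordinate and $|t|<10Y$ its second, then this difference is a period. The same holds for $V$, with $|s|<10X$ and $|t|\le2R$.

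The vertex $q$ provides a period of norm at most $1$. From now on $(s,t)$ is a period of minimal norm $\omega\le1$, and $\gamma$ is the corresponding element.

\begin{lemma}\label{lem:dominate}
There are a curve $x$ with $gx\neq x$, signs $\sigma,\sigma'\in\{\pm1\}$ and a number $\kappa=O(a^{-1/2})$ such that
\begin{equation}\label{eq:dom}
 i(x,y)\le\kappa\,\bigl(i(A,y)+i(B,y)\bigr)
\end{equation}
whenever $A\in\{c,d_\sigma\}$, $B\in\{d,c_{\sigma'}\}$, and $y$ is simple or lies in the $\Mod(S)$-orbit of $x$.
\end{lemma}

We prove this in the next two subsections, according to the size of $\omega$.

\subsection{The case $\omega\le6/R$}
Here $|s|,|t|=O(1)$. Let $x$ be the primitive root of the class of $\gamma$. The row $l_0$ crosses $\gamma^km_0=m_{ks}$ whenever $|ks|\le X$. So by \eqref{eq:count} the number $n=|\tw_x(c)-\tw_x(d)|$ is at least a positive constant times $\sqrt a$. By Lemma \ref{lem:spiral} the curve $x$ is simple. Exchanging signs if necessary, we assume that $\tw_x(c)>\tw_x(d)$.

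We claim that for some $\sigma$ the curve $d_\sigma$ crosses $x$ and $\tw_x(d_\sigma)\ge\tw_x(c)-C$. If not, Lemma \ref{lem:spiral} gives
\[
 i(c,e)=i(T_x^{-1}c,e)+i(c,x)\,i(x,e)\qquad\text{for }e=d_{-1},\,d,\,d_1 ,
\]
the formula being trivial when $e$ does not cross $x$. Both $T_x^{-1}c$ and $x$ meet $d$ fewer than $a$ times, so they satisfy \eqref{eq:convex} with $d$. Then so does $c$, a contradiction. Symmetrically, some $c_{\sigma'}$ crosses $x$ and has $\tw_x(c_{\sigma'})\le\tw_x(d)+C$.

Thus $\tw_x(A)-\tw_x(B)\ge n-2C$ for all four choices of $A$ and $B$. If a simple curve $y$ crosses $x$, then $\tw_x(y)$ is at distance at least $n/2-C$ from $\tw_x(A)$ or from $\tw_x(B)$. Lemma \ref{lem:spiral} now gives $i(A,y)+i(B,y)\ge(n/2-2C)\,i(x,y)$. As $x$ is simple, this proves \eqref{eq:dom}.

Finally $\tw_x(d_\sigma)-\tw_x(d)\ge n-C>M+3$. By \eqref{eq:rho}, $g$ does not fix $x$.

\subsection{The case $\omega>6/R$}
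Let $x$ be the class of $\gamma$. We shall represent $x$ by many different loops and average over them. Put $\Omega=[-X,X]\times[-Y,Y]$, and let $U$ be the set of images in $S$ of the vertices of $\Omega$.

\subsubsection{There are many base points}
We claim that
\begin{equation}\label{eq:U}
 |U|\ge\eps\max(|s|Y,\,|t|X).
\end{equation}
Two distinct vertices of $\Omega$ with the same image differ by a period of norm at most $2\eps$. If $\omega>2\eps$ there is no such period, so $|U|\ge4XY$ and the claim follows.

Suppose that $\omega\le2\eps$, and let $(s',t')$ be such a difference, realised by $\delta$. By Lemma \ref{lem:overlap}, $\gamma\delta$ and $\delta\gamma$ agree at the origin. So $\gamma$ and $\delta$ commute and lie in one cyclic group. They shift the ordered set of lifts of $d$ crossing their common axis by $s$ and $s'$ places, and the corresponding set for $c$ by $t$ and $t'$ places. Hence $(s',t')$ is proportional to $(s,t)$.

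Each fibre over $U$ is therefore a collinear, $\omega$-separated set of diameter at most $2\eps$. It has at most $4\eps/\omega$ points. So $|U|\ge XY\omega/\eps$, which implies \eqref{eq:U} because $\omega\ge|s|/L$ and $\omega\ge|t|/R$.

\subsubsection{Strands}
For a vertex $(i,j)$ of $\Omega$ consider the grids
\begin{align*}
 Q^h(i,j)&=[\min(i,i+s),\,\max(i,i+s)+6]\times[j,j+6]\ \subset H,\\
 Q^v(i,j)&=[i,i+6]\times[\min(j,j-t),\,\max(j,j-t)+6]\ \subset V .
\end{align*}
The first has seven rows, of length $\ell=|s|+6$. Four of them are oriented in the same direction. If two of these four have intersecting projections, we obtain a period $(s',t')$ with $|t'|\le6$, where $|s'|$ is the distance along $c$ between their initial points. Since $6/R<\omega\le\|(s',t')\|$, we have
\[
 |s'|\ge\omega L\ge\max(|s|,6)\ge\ell/2 .
\]
Four arcs of length $\ell<a/3$ on a circle of length $a$ cannot intersect pairwise if their initial points are pairwise at least $\ell/2$ apart. So two of the rows have disjoint projections. By Lemma \ref{lem:gap}, some lift of $d_1$ or $d_{-1}$ traverses $Q^h(i,j)$ from left to right.

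For the columns of $Q^v(i,j)$ the argument is the same. A period with $|s'|\le6$ has $|s'|/L\le6/R<\omega$, so $|t'|\ge\omega R\ge\max(|t|,6)$. Hence some lift of $c_1$ or $c_{-1}$ traverses $Q^v(i,j)$ from bottom to top.

For each $u\in U$ choose a vertex $(i,j)$ of $\Omega$ above it, and two such traversing lines. On a subset $U'$ with $|U'|\ge|U|/4$, these lines are lifts of the same two curves $d_\sigma$ and $c_{\sigma'}$.

\subsubsection{Averaging}
Fix $A\in\{c,d_\sigma\}$ and $B\in\{d,c_{\sigma'}\}$. For $u\in U'$ we have a lift $l'$ of $A$ traversing $Q^h(i,j)$ from left to right and a lift $m'$ of $B$ traversing $Q^v(i,j)$ from bottom to top. For $A=c$ or $B=d$ we simply take a row or a column.

The lines $l'$ and $m'$ meet in $[i,i+6]\times[j,j+6]$. The element $\gamma$ maps $[i,i+6]\times[j-t,j-t+6]$ onto $[i+s,i+s+6]\times[j,j+6]$, so $l'$ meets $\gamma m'$ in the latter square. Thus $x$ is represented by a loop consisting of the projections of a segment of $l'$ inside $Q^h(i,j)$ and a segment of $m'$ inside $Q^v(i,j)$.

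A point of $S$ has at most $48(|s|+6)$ preimages in the disjoint union of the grids $Q^h(i,j)$, taken over $u\in U'$. Indeed, a lift of the point lies in at most four closed squares. Each has two possible identifications with the standard square and $6(|s|+6)$ possible positions in $Q^h$, and these data determine $u$ and the preimage. The corresponding bound for $Q^v$ is $48(|t|+6)$.

Let $y$ be any curve, represented by its geodesic, pushed off slightly if that coincides with $A$ or $B$. Summing its crossings with our loops gives
\[
 |U'|\;i(x,y)\le48(|s|+6)\,i(A,y)+48(|t|+6)\,i(B,y).
\]
By \eqref{eq:U} this is \eqref{eq:dom}, with $\kappa=O(1/X+1/Y)$.

\subsubsection{The curve $x$ is moved}
Suppose that $gx=x$. Then $i(x,c_{\pm1})=i(x,c)=|t|>0$. The grids $Q^v(i,0)$ with $i=0,7,14,\ldots\le X$ are disjoint. So for some sign $\nu$ there are at least $X/14$ distinct lifts $m'$ of $c_\nu$ which traverse one of them.

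Each such $m'$ crosses both $l_0$ and $l_{-t}=\gamma^{-1}l_0$ in the same vertical direction. Hence $l_0$ crosses $m'$ and $\gamma m'$ with the same sign. These two lines are distinct, since $i(x,c_\nu)>0$. By Lemma \ref{lem:bicorn}, $m'$ crosses the axis of $\gamma$.

The lifts of $c_\nu$ crossing this axis fall into $|t|\le R$ orbits under $\langle\gamma\rangle$. One orbit therefore contains at least
\[
 X/(14R)\ge\eps\Lambda^2/2\ge M+5
\]
lines crossing $l_0$. But $g$ fixes the primitive root of $x$, and \eqref{eq:count} and \eqref{eq:rho} for this root allow at most $M+4$ such lines. So $gx\ne x$. This completes the proof of Lemma \ref{lem:dominate}.

\subsection{Proof of Proposition \ref{prop:witness}}
Take $x$ as in Lemma \ref{lem:dominate}. Applying \eqref{eq:dom} twice with $(A,B)=(c,d)$ gives $i(x,x)\le2\kappa^2a$. In the same way, for any two admissible pairs $(A,B)$ and $(A',B')$,
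\[
 i(x,gx)\le\kappa^2\bigl(i(A,gA')+i(A,gB')+i(B,gA')+i(B,gB')\bigr).
\]
We choose the pairs as follows.
\[
\begin{array}{c|c|c|c}
 (\sigma,\sigma')&(A,B)&(A',B')&(gA',gB')\\\hline
 (1,-1)&(d_1,d_0)&(c_0,c_{-1})&(c_1,c_0)\\
 (-1,1)&(c_0,c_1)&(d_{-1},d_0)&(d_0,d_1)\\
 (1,1)&(d_1,c_1)&(c_0,d_0)&(c_1,d_1)\\
 (-1,-1)&(c_0,d_0)&(d_{-1},c_{-1})&(d_0,c_0)
\end{array}
\]
In each case all four terms are zero or bounded by \eqref{eq:known}. Hence $i(x,gx)\le8\kappa^2a=O(1)$. The primitive root of $x$ satisfies (ii). \qed

\section{Congruence subgroups}\label{sec:congruence}

We write $g_n\to1$ if the sequence $g_n$ eventually lies in each congruence subgroup. This property is preserved when each term is replaced by a conjugate.

\subsection{Finite covers}
We use the following facts.
\begin{enumerate}[(i)]
\item Non-conjugate elements of $\pi$ remain non-conjugate in some finite quotient \cite{Ste}.
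\item A product of finitely many cosets of finitely generated subgroups of $\pi$ is closed in the profinite topology. This is \cite[Theorem 1.1]{Min}, which applies by Scott's theorem \cite{Sco} that these subgroups are separable.
\item Tuples of primitive curves of a given size, with bounded intersection and self-intersection numbers, form finitely many $\Mod(S)$-orbits. Indeed, a generic representative is a graph of bounded size in $S$.
\end{enumerate}

Let $\hat S\to S$ be the cover given by a characteristic subgroup $\Pi$ of finite index. The closed geodesics above a primitive curve are its \emph{elevations}. We write $\langle\cdot,\cdot\rangle$ for the algebraic intersection form of $\hat S$. Summing over the elevations of $x$ and $y$ gives
\begin{equation}\label{eq:alg}
 \sum|\langle\hat x,\hat y\rangle|\le[\pi:\Pi]\;i(x,y).
\end{equation}
An element of $\Gamma([\Pi,\Pi]\Pi^k)$ has a lift acting trivially on $H_1(\hat S;\ZZ/k)$. So if $g_n\to1$, then for each $k$ such lifts $\hat g_n$ exist for large $n$. The idea of detecting crossings in the homology of covers is not new; see \cite{BZ,WX}.

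\begin{lemma}\label{lem:stable}
Let $g_n\to1$.
\begin{enumerate}[(a)]
\item If $c_n,d_n$ are simple and $i(c_n,d_n)$ is bounded, then $i(g_nc_n,d_n)\ge i(c_n,d_n)$ for large $n$.
\item If $x_n$ is primitive and $i(x_n,x_n)$ and $i(g_nx_n,x_n)$ are bounded, then $g_nx_n=x_n$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. By (iii) we may conjugate and pass to a subsequence so that $(c_n,d_n)=(c,d)$ is constant. The points of $c\cap d$ correspond to distinct double cosets of the two cyclic groups. By (ii) these remain distinct in some characteristic finite quotient $\pi/\Pi$. Then all crossings between two given elevations of $c$ and $d$ lie over one point of $S$, and so have the same sign. Thus \eqref{eq:alg} is an equality for $(c,d)$.

For $k$ large enough, the congruence $\langle\hat g_n\hat c,\hat d\rangle\equiv\langle\hat c,\hat d\rangle\pmod k$ implies $|\langle\hat g_n\hat c,\hat d\rangle|\ge|\langle\hat c,\hat d\rangle|$ for all pairs of elevations. Now \eqref{eq:alg} for $(g_nc,d)$ gives a contradiction.

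If (b) fails, we may likewise assume that $x_n=x$ and $g_nx=x'\neq x$ are constant. By (i) these classes differ in some characteristic finite quotient. For large $n$, $g_n$ acts on that quotient by an inner automorphism, a contradiction.
\end{proof}

\subsection{Profinite twists}
Removing the twisting of an element takes it out of the congruence subgroup. The next lemma shows that this does no harm.

\begin{lemma}\label{lem:far}
Let $Z$ be a simple multicurve, and let $g_n\to1$ fix each of its components. Put $h_n=g_n\prod_{z\in Z}T_z^{m_{n,z}}$, and assume that each sequence $m_{n,z}$ converges to an element of $\widehat\ZZ\setminus\ZZ$. Let $x_n,y_n$ be primitive curves such that
\[
 i(x_n,x_n),\quad i(y_n,y_n),\quad i(x_n,y_n),\quad i(h_nx_n,y_n)
\]
are bounded. Then for large $n$ no component of $Z$ crosses both $x_n$ and $y_n$.
\end{lemma}

\begin{proof}
Suppose that $z\in Z$ crosses both curves along a subsequence. Write $T=T_z$ and $m_n=m_{n,z}$.

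We first simplify the curves. Take a lift of $x_n$ crossing a lift $\tilde z$ of $z$. Let $\tilde z_-,\tilde z_+$ be the lifts of $Z$ which it crosses just before and just after $\tilde z$, and let $\gamma_\pm$ be the positive generators of their stabilisers. Let $x_n'$ be the class of $\gamma_+\gamma_-$. In the tree dual to $Z$, the elements $\gamma_\pm$ fix the two ends of the edge $\tilde z$ but not the edge itself. So $x_n'$ crosses $z$ twice and crosses no other component of $Z$. Define $y_n'$ in the same way.

The curve $x_n'$ is represented by a loop $\alpha z_+\alpha^{-1}z_-$. Here $z_\pm$ are components of $Z$, and $\alpha$ consists of two consecutive arcs of $x_n\setminus Z$. Since $h_n$ fixes the components of $Z$, the curve $h_nx_n'$ is obtained from the geodesic $h_nx_n$ by the same recipe. Counting crossings on slightly perturbed copies of these loops shows that the four numbers in the statement remain bounded for $x_n',y_n'$.

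Pass to primitive roots. By (iii) we may conjugate and extract so that $x'_n=x$ and $y'_n=y$ are constant, as is $Z$. Then $i(g_nT^{m_n}x,y)$ is bounded.

Next we find a characteristic cover and elevations $\hat x,\hat y$ with
\[
 b=\sum_{\hat z}\langle\hat x,\hat z\rangle\langle\hat y,\hat z\rangle\neq0 ,
\]
the sum being over the elevations of $z$. Take lifts $l,l'$ of $x,y$ crossing a common lift of $z$, and orient $x,y$ so that they cross it with the same sign. The lifts of $z$ are disjoint, so $l$ and $l'$ cross every other common lift with the same sign as well.

Let $p\in x\cap z$ and $q\in y\cap z$ be crossings of opposite signs. Consider the elements of $\pi$ which take a lift of $z$ crossing $l$ over $p$ to a lift of $z$ crossing $l'$ over $q$. They form a set $\Stab(l')\,\delta\,\Stab(\tilde z_p)\Stab(l)$, where $\tilde z_p$ is one lift of the first kind. This set does not contain $1$. By (ii) some characteristic subgroup $\Pi$ of finite index misses all of these finitely many sets. Let $\hat x,\hat y$ be the images of $l,l'$ in the corresponding cover. When $b$ is expanded as a sum over pairs of crossings, every term equals $+1$ and there is at least one term. So $b>0$.

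Let $e$ be the degree of the elevations of $z$. For large $n$ write $m_n=r+em_n'$ with $r$ constant. Then $m_n'$ converges to some $m'\in\widehat\ZZ\setminus\ZZ$. By \eqref{eq:lip}, $i(g_nT^{em'_n}x,y)$ is still bounded. The map $T^e$ lifts to the product $\hat T$ of the twists about all $\hat z$. For each $k$ and all large $n$ we therefore have
\[
 \langle\hat g_n\hat T^{m_n'}\hat x,\hat y\rangle\equiv\langle\hat x,\hat y\rangle\pm b\,m'\pmod k ,
\]
with a fixed sign. By \eqref{eq:alg} the left side is bounded independently of $k$ and $n$. Hence $bm'\in\ZZ$. Since $\widehat\ZZ/\ZZ$ is torsion-free, $m'\in\ZZ$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Suppose that every congruence subgroup contains an element which is not convex. Choose such elements $g_n\to1$. Let $Z_n$ be the union of the components $z$ of $Z(g_n)$ with $|\rho_z(g_n)|\ge M_0$. After conjugating and extracting, $Z_n=Z$ is constant.

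Twisting about one component does not change $\rho_z$ for the others. So repeated use of Lemma \ref{lem:untwist} shows that
\[
 h_n=g_n\prod_{z\in Z}T_z^{m_{n,z}}
\]
is not convex, whatever the exponents. Choose them so that $|\rho_z(g_n)+m_{n,z}|\le1$, and extract so that they converge in $\widehat\ZZ$. Whenever the limit of $m_{n,z}$ is an integer, subtract this integer from $m_{n,z}$.

There is now an $M$ with $|\rho_x(h_n)|\le M$ for all $n$ and all primitive $x$ fixed by $h_n$. Indeed, if $x$ crosses $Z$ then $\rho_x(h_n)=0$. If $x$ is a component of $Z$, the bound follows from the choice of exponents. Otherwise $g_n$ fixes $x$ and $|\rho_x(h_n)|=|\rho_x(g_n)|<M_0$.

If $m_{n,z}\to0$ in $\widehat\ZZ$, then $T_z^{m_{n,z}}\to1$. In that case we absorb this factor into $g_n$ and delete $z$ from $Z$. This leaves $h_n$ unchanged and puts it in the form required by Lemma \ref{lem:far}. We apply Proposition \ref{prop:witness} to $h_n$. Along a subsequence, the same alternative always holds.

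In case (i) we have bad pairs $(c_n,d_n)$ with $i(c_n,d_n)\le N$, and hence $i(h_nc_n,d_n)\le2N$. By Lemma \ref{lem:far}, for large $n$ each twist $T_z$ with $z\in Z$ fixes $c_n$ or $d_n$. These twists commute with each other and with $g_n$. Therefore
\[
 i(h_n^{\pm1}c_n,d_n)=i(g_n^{\pm1}c_n,d_n)\ge i(c_n,d_n)
\]
by Lemma \ref{lem:stable}(a). So the pair is not bad, a contradiction.

In case (ii) we have primitive curves $x_n\neq h_nx_n$ with $i(x_n,x_n)$ and $i(h_nx_n,x_n)$ bounded. Lemma \ref{lem:far} with $y_n=x_n$ shows that $x_n$ eventually does not cross $Z$. Hence $h_nx_n=g_nx_n$, and this equals $x_n$ by Lemma \ref{lem:stable}(b). This is again a contradiction, and \eqref{eq:convex} is proved.

It remains to treat lengths. By Lemma \ref{lem:smooth} and symmetry, \eqref{eq:convex} holds for $c$ simple and $d$ an arbitrary curve. Weighted curves are dense in the space of geodesic currents, the intersection form is continuous on it, and hyperbolic length is intersection with the Liouville current \cite{Bon}. So \eqref{eq:convex} holds with $i(\cdot,d)$ replaced by the length in any hyperbolic metric. Applying it to the curves $g^kc$ gives the last assertion. \qed

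\begin{thebibliography}{99}

\bibitem{BW} N.~Bengi and D.~T.~Wise, \emph{Residually finite groups that do not virtually have the unique product property}, arXiv:2602.11819.

\bibitem{BZ} M.~Boggi and P.~Zalesskii, \emph{Characterizing closed curves on Riemann surfaces via homology groups of coverings}, arXiv:1111.2373.

\bibitem{Bon} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. \textbf{92} (1988), 139--162.

\bibitem{Bow} B.~H.~Bowditch, \emph{A variation on the unique product property}, J. London Math. Soc. (2) \textbf{62} (2000), 813--826.

\bibitem{Del} T.~Delzant, \emph{Sur l'anneau d'un groupe hyperbolique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 381--384.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FN} S.~P.~Fisher and A.~Ng, \emph{Outer automorphism groups and the Atiyah Conjecture}, arXiv:2606.19606.

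\bibitem{Gar} G.~Gardam, \emph{A counterexample to the unit conjecture for group rings}, Ann. of Math. (2) \textbf{194} (2021), 967--979.

\bibitem{HKM} K.~Honda, W.~H.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007), 427--449.

\bibitem{Ker} S.~P.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. (2) \textbf{117} (1983), 235--265.

\bibitem{KR} S.~Kionke and J.~Raimbault, \emph{On geometric aspects of diffuse groups}, with an appendix by N.~Dunfield, Doc. Math. \textbf{21} (2016), 873--915.

\bibitem{Luo} F.~Luo, \emph{Some applications of a multiplicative structure on simple loops in surfaces}, arXiv:math/9907059.

\bibitem{MM} H.~A.~Masur and Y.~N.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{Min} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006), 1090--1100.

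\bibitem{Ng} A.~Ng, \emph{Virtual first Betti number of GGS groups}, arXiv:2505.23269.

\bibitem{PS} P.~Przytycki and A.~Sisto, \emph{A note on acylindrical hyperbolicity of mapping class groups}, Adv. Stud. Pure Math. \textbf{73} (2017), 255--264.

\bibitem{RW} C.~Rourke and B.~Wiest, \emph{Order automatic mapping class groups}, Pacific J. Math. \textbf{194} (2000), 209--227.

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565; correction, ibid. \textbf{32} (1985), 217--220.

\bibitem{Ste} P.~F.~Stebe, \emph{Conjugacy separability of certain Fuchsian groups}, Trans. Amer. Math. Soc. \textbf{163} (1972), 173--188.

\bibitem{Str} A.~Strojnowski, \emph{A note on u.p. groups}, Comm. Algebra \textbf{8} (1980), 231--234.

\bibitem{Thu} D.~P.~Thurston, \emph{Geometric intersection of curves on surfaces}, preprint.

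\bibitem{Vor} Y.~Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. \textbf{385} (2005), 205--258.

\bibitem{WX} Z.~Wang and X.~Xu, \emph{Profinite rigidity of simple closed curves in surface groups}, arXiv:2607.16147.

\end{thebibliography}

\end{document}
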